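\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bc}{\operatorname{bc}}
\newcommand{\reach}{\rightsquigarrow}

\title{Planar Reachability with Logarithmic Labels\\ and a Constant Number of Comparisons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give the vertices of any planar digraph labels of $O(\log n)$ bits such that reachability between two vertices is decided in constant time from their two labels. A label is a constant number of integers, and a query only compares them. The label length is asymptotically optimal, and the labels can be computed in polynomial time. The best earlier labels had $O(\log^2 n)$ bits [Thorup, JACM'04]. As a consequence, posets with planar cover graphs have bounded Boolean dimension, which answers a question of Ne\v{s}et\v{r}il and Pudl\'ak from 1989.
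\end{abstract}

\section{Introduction}

Reachability in a digraph with $n$ vertices can be stored centrally or locally. An \emph{oracle} is one data structure that tells, given $u$ and $v$, whether there is a dipath from $u$ to $v$. A \emph{labeling} attaches a bit string to each vertex, and must answer from the strings of $u$ and $v$ alone. The vertices of a dipath need distinct labels, so the best one can hope for is $O(\log n)$ bits and constant decoding time. An array of such labels is in particular an oracle with linear space and constant query time. General digraphs are far from this: their optimal label length is $n/4+o(n)$ bits~\cite{BEGS}.

For planar digraphs, Thorup~\cite{Thorup} gave labels of $O(\log^2 n)$ bits and an oracle of $O(n\log n)$ words. Holm, Rotenberg and Thorup~\cite{HRT} brought the oracle down to $O(n)$ words with constant query time. Their queries follow level-ancestor pointers into data kept at other vertices, so the bound for labels did not move. Blake, Micek and Trotter~\cite{BMT} obtained $O(\log n)$ bits when one vertex reaches all the others. The October 2026 version of their paper lists the general case as open.

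We settle the general case. For an absolute constant $c$, each vertex $v$ gets integers $p_1(v),\dots,p_c(v)$ and $q_1(v),\dots,q_c(v)$ between $1$ and $2n$. Whether $u$ reaches $v$ is a fixed Boolean function of the $c$ comparisons $p_j(u)\le q_j(v)$ (Theorem~\ref{thm:main}). Thus the space and query bounds of~\cite{HRT} can be met with the space spread evenly over the vertices, and with no access to anything but the two labels. In genus $g$ we get labels of $O((g+1)\log n)$ bits (Corollary~\ref{cor:genus}).

Because queries only compare, the result also applies to posets. Ne\v{s}et\v{r}il and Pudl\'ak~\cite{NP} asked whether planar posets have bounded Boolean dimension. We show that they do, even if only the cover graph is planar (Theorem~\ref{thm:bdim}).

In one respect we do not match~\cite{HRT}: their oracle is built in linear time, while we claim only polynomial time. Our constant $c$ is also very large.

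\paragraph{Computational model}
We use the practical RAM of~\cite{HRT}, with words of $\Omega(\log n)$ bits. A query makes $c$ word comparisons and looks up the outcome in a table of constant size that is the same for all graphs.

\paragraph{Other related work}
Two linear orders describe reachability in a planar s-t-graph with $s$ and $t$ on the outer face~\cite{Kameda}. No constant number of linear \emph{extensions} does so in general, since planar posets have unbounded dimension~\cite{Kelly}. Their local dimension is unbounded too~\cite{BGT}. Boolean dimension was known to be bounded for cover graphs of bounded treewidth~\cite{FMM}, for posets of bounded cliquewidth~\cite{JMPW}, and for planar cover graphs with a unique minimal element~\cite{BMT}. The last result is the closest to ours.

\paragraph{Techniques}
We show that constantly many comparisons suffice for each of the following problems, using the earlier ones for the later.
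\begin{enumerate}
\item Given two trees drawn on opposite sides of a line, does a vertical path in one meet a root path in the other? See Section~\ref{sec:trees}.
\item Reachability in an acyclic plane digraph made of an out-tree and an arbitrary graph with edges into it. See Section~\ref{sec:greentree}.
\item The same, with any single-source graph in place of the tree. These are the In-Out graphs of~\cite{HRT}. See Section~\ref{sec:greenany}.
\item Reachability in any planar digraph, through the layering of~\cite{Thorup}. See Section~\ref{sec:general}.
\end{enumerate}

Balanced separators cost a number per level, so we avoid them. For problem 1 we use the tripod partition of Dujmovi\'c, Joret, Micek, Morin, Ueckerdt and Wood~\cite{DJMMUW}, which refines a construction of Pilipczuk and Siebertz~\cite{PS}. It may have linear depth, but its paths can be colored so that all paths of one color share a constant number of linear orders.

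Problems 2 and 3 rest on one lemma about single-source graphs (Lemma~\ref{lem:expose}). It replaces such a graph by three graphs in which each vertex lies on the outer face of its own backward closure. We apply it once to each side of an In-Out graph. Backward closures and their two-sided faces are central in~\cite{HRT}. Our left and right trees and our blocks are adapted from the leftmost and rightmost paths, shadows and reversing elements of~\cite{BMT}.

\section{Preliminaries}\label{sec:prelim}

We write $u\reach v$ if there is a dipath, possibly of length $0$, from $u$ to $v$. In a rooted tree, a node counts as its own ancestor. A \emph{vertical path} goes from a node up to one of its ancestors, its \emph{top}. The \emph{root path} of a node is the vertical path from it to the root.

\begin{definition}
A relation $R\subseteq U\times V$ has \emph{cost} at most $c$ if there are real functions $p_1,\dots,p_c$ on $U$ and $q_1,\dots,q_c$ on $V$ such that the outcomes of the tests $p_j(u)\le q_j(v)$ determine whether $(u,v)\in R$. A relation is \emph{simple} if its cost is bounded by an absolute constant. A function of $(u,v)$ with a bounded number of values is simple if its level sets are.
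\end{definition}

We use the following facts without comment. Boolean combinations of boundedly many simple relations are simple. We may exchange $U$ and $V$, and we may replace $u$ by any function of $u$, and $v$ by any function of $v$. A property of $u$ alone, or of $v$ alone, is simple. The ancestor relation of a forest is simple, by preorder numbers.

The first lemma combines many instances into one. Disjoint unions are a special case.

\begin{lemma}\label{lem:subst}
Let $U$ be partitioned into sets $U_i$. For each $i$, let $\varphi_i$ be a map on a set $V_i\subseteq V$, and let $R_i\subseteq U_i\times\varphi_i(V_i)$ have cost at most $c$. Suppose that any two of the sets $V_i$ are disjoint, or else one of them lies in a single fiber of the map of the other. Then
\[
\{(u,v)\mid u\in U_i,\ v\in V_i \text{ and } (u,\varphi_i(v))\in R_i \text{ for some } i\}
\]
has cost bounded by a function of $c$.
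\end{lemma}
\begin{proof}
The sets $V_i$ and the fibers form a laminar family. So for each $j\le c$ there is a linear order of $V$ in which every $V_i$ is an interval, with its fibers sorted by the function $q_j$ of $R_i$. An element $u\in U_i$ stores the ends of $V_i$ and the position of its threshold $p_j(u)$ in each order. It also stores the truth table of $R_i$.
\end{proof}

For the next two lemmas, fix a rooted tree whose leaves are the elements of the disjoint sets $U$ and $V$. Given $u\in U$ and $v\in V$, let $\nu$ be their lowest common ancestor, and let $\nu_u$ and $\nu_v$ be its children towards $u$ and $v$. Both lemmas are in essence contained in~\cite{FMM,JMPW}; we include short proofs.

\begin{lemma}\label{lem:keys}
If every node has a key in $\mathbb R\cup\{\pm\infty\}$, the outcome of comparing the keys of $\nu_u$ and $\nu_v$ is simple. If the nodes have boundedly many colors, the colors of $\nu_u$, $\nu_v$ and $\nu$ are simple.
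\end{lemma}
\begin{proof}
Take two depth-first orders that visit children by increasing key and break ties in opposite ways. They disagree on $u,v$ exactly when the two keys are equal. Otherwise they show which key is smaller. For keys in $\{0,1\}$, add a third order that differs from the first by reversing only the ties with key $1$. The three orders determine both keys. Colors are read bit by bit, and the color of $\nu$ is a function of $\nu_u$.
\end{proof}

\begin{lemma}\label{lem:states}
Suppose each node has at most $k$ \emph{states}, each leaf has exactly one, and each non-root node has a map from its states to those of its parent. Thus a leaf has a state at each of its ancestors. If some states are marked, then the relation ``the state of $u$ at $\nu_u$ is marked'' has cost bounded by a function of $k$.
\end{lemma}
\begin{proof}
We use induction on $k$. The case $k=1$ is Lemma~\ref{lem:keys}.

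The lemma for a given $k$ also answers the question at the \emph{grandchild} of $\nu$ towards $u$. To see this, bypass all inner non-root nodes of odd depth, or all those of even depth, and compose the maps. In one of these two trees the grandchild has become a child of $\nu$. Lemma~\ref{lem:keys} gives the parity of the depth of $\nu$, and so tells which.

Let $k\ge2$. Call an edge \emph{full} if its map has an image of size $k$, and call the components of the full edges \emph{pieces}. Each leaf is a piece. The maps inside a piece are bijections, so we can number the states so that these maps preserve numbers. Contract the pieces. The root piece gets one state. The states of any other piece are the image of the map leaving its top node, so there are fewer than $k$. The old maps induce new ones.

If $\nu_u=u$, the question concerns $u$ alone. Otherwise let $P$ be the piece containing $\nu_u$, and let $P'$ be its child towards $u$. The new state of $u$ at $P'$ is an old state at a node of $P$, and it has the same number as the state of $u$ at $\nu_u$. The lowest common ancestor in the contracted tree is the piece containing $\nu$. So $P'$ is its child if the edge $\nu_u\nu$ is full, and its grandchild if not. In both cases induction gives the number. Lemma~\ref{lem:keys} tells which case holds, and which numbers are marked at $\nu_u$.
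\end{proof}

Number the states at each node from $1$ to $k$, where $k$ is a constant. By Lemma~\ref{lem:states}, the state numbers of $u$ at $\nu_u$ and at $\nu$ are simple, and likewise for $v$. So is any function with boundedly many values that depends only on $\nu$ and the two states at $\nu$, because its table is a color of $\nu$.

\section{Two trees on a line}\label{sec:trees}

\begin{definition}
An \emph{interval system} on a finite linear order $X$ assigns to each $x\in X$ an interval $A_x\ni x$ such that $y\in A_x$ implies $A_y\subseteq A_x$. In its \emph{left tree}, the parent of $y$ is the largest $x<y$ with $y\in A_x$. If there is no such $x$, the parent is an extra root at $-\infty$. The \emph{right tree} is symmetric.
\end{definition}

The ancestors of $y$ in the left tree, apart from the root, are exactly the $x\le y$ with $y\in A_x$. The edges of the tree can be drawn without crossings on one side of the line. Indeed, if $x<x'<y<y'$ and $x'$ is the parent of $y'$, then $y\in A_{x'}$, so $x$ is not the parent of $y$.

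The goal of this section is the following.

\begin{theorem}\label{thm:line}
Let $A$ and $B$ be interval systems on $X$. The following relation between triples $(\pi,l,r)\in X^3$ and points $v\in X$ is simple: there is an $x\in[l,r]$ with $\pi\in A_x$ and $v\in B_x$.
\end{theorem}

We derive it from a lemma whose proof is deferred to Section~\ref{sec:core}.

\begin{lemma}\label{lem:core}
Let $F$ be the left or right tree of one interval system on $X$, and $T$ the left or right tree of another. Then $X$ can be partitioned into vertical paths of $F$, called \emph{segments}, such that the following relation is simple. It holds between a vertical path of $F$ that ends at the top of a segment and a point $v\in X$ if the path shares an element with the root path of $v$ in $T$.
\end{lemma}

In particular, the lemma decides whether two root paths share an element of $X$.

\begin{proof}[Proof of Theorem~\ref{thm:line}]
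The set $\{x\in[l,r]\mid\pi\in A_x\}$ is the union of a vertical path in the left tree of $A$ and one in the right tree. The set $\{x\mid v\in B_x\}$ is the union of the root paths of $v$ in the two trees of $B$. By symmetry, it suffices to test a vertical path in a tree $F$ of $A$ against the root path of $v$ in the left tree $T$ of $B$.

Lemma~\ref{lem:core} handles all of the vertical path except its part in the last segment $P$. That part is $P\cap[y,y']$ for some $y\le y'$ in $P$. If $v<y$, the root path of $v$ misses it. If $v>y'$, they meet exactly when $v$ is at most the largest right end of an interval $B_x$ with $x\in P\cap[y,y']$. This is one comparison.

Suppose $y\le v\le y'$. Let $P_x$ be the segment containing $x$, and put $A'_x=[\min P_x,x]$. Edges of $F$ do not cross. Hence a segment with an element between two consecutive elements of another segment lies entirely between them. It follows that $A'$ is an interval system, and that the root path of $y$ in its right tree meets $[y,y']$ in exactly $P\cap[y,y']$. That root path has no element below $y$, and the root path of $v$ in $T$ has none above $y'$. So it is enough to test whether these two root paths meet, using Lemma~\ref{lem:core} again.
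\end{proof}

\subsection{Partitioning into vertical paths}

The next lemma is the tripod construction of~\cite{DJMMUW}. We recall the proof because we need the order of the parts.

\begin{lemma}\label{lem:tripod}
Let $\Gamma$ be a plane triangulation with a spanning tree rooted at an outer vertex $o$, whose children include the other two outer vertices. The vertices can be partitioned into a sequence of vertical paths, called \emph{parts}, starting with $\{o\}$ and the other two outer vertices as singletons, such that:
\begin{enumerate}
\item the parent of the top of any part other than $\{o\}$ lies in an earlier part;
\item after deleting any initial sequence of parts, each remaining component has neighbors in at most $12$ deleted parts.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts are placed in groups of at most three, called tripods. The outer vertices form the first tripod. We maintain that each unplaced vertex is inside a \emph{cell}. A cell is a cycle of placed vertices, with none inside it, that splits into three nonempty paths, each contained in one tripod.

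Take a cell with a vertex inside. Color each vertex on or inside it by the one of the three paths where its root path first meets the cycle. Sperner's lemma gives an inner face with all three colors. Follow the root paths of its vertices up to, but not including, the cycle. These are three disjoint vertical paths, and the nonempty ones form the next tripod.

The face and the three paths cut the cell into at most three smaller cycles. Each consists of subpaths of two of the old paths and a path in the new tripod. If the last is empty, split one of the other two. So the new cycles are cells. At any time, a component of unplaced vertices has neighbors only in the three tripods of its cell and in the tripod being placed.
\end{proof}

\subsection{Deciding whether two paths meet}\label{sec:core}

\begin{proof}[Proof of Lemma~\ref{lem:core}]
Draw $F$ above one copy of $X$ and $T$ below a second copy. Join the two copies of each element by an edge, called a \emph{contact}. At either end, the contact is next to the parent edge in the rotation. So we can subdivide the parent edge and move the contact to the new vertex. Now \emph{each end of a contact has exactly one child}. Enclose the drawing in a triangle, make one corner $o$ the parent of the other two corners and of both roots, and triangulate. Call the result $\Gamma$.

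Apply Lemma~\ref{lem:tripod}. Apart from the three corners, each part lies in $F$ or in $T$. Two elements of $X$ are in the same segment if the $F$-ends of their contacts are in the same part. We are given $u\in F$, a part $P\subseteq F$ on its root path, and $v\in T$. We must decide whether a contact joins the path from $u$ to the top of $P$ with the root path of $v$.

\paragraph{Carriers}
For a part $Z$, let $\Gamma_Z$ be the component containing $Z$ after all earlier parts are deleted. Let $N(Z)$ be the set of earlier parts adjacent to $\Gamma_Z$, so $|N(Z)|\le12$. Any two sets $\Gamma_Z$ are nested or disjoint. A root path moves from later parts to earlier ones. Hence a root path that meets $\Gamma_Z$ starts in $\Gamma_Z$. When it leaves, it enters a part in $N(Z)$ and does not return. In particular, our path from $u$ is the portion of its root path inside $\Gamma_P$.

The \emph{carrier} of a contact is the earlier of the two parts containing its ends. We say that $Z$ \emph{joins} $u$ and $v$ if some contact with carrier $Z$ has an end on each of their root paths. This implies $u,v\in\Gamma_Z$.

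A contact leaving our path has its carrier inside $\Gamma_P$, or has its $T$-end in a part of $N(P)$. The second kind is easy. For each part of $N(P)$ in $T$, store with $(u,P)$ its highest vertex that has a contact to our path, and test whether that vertex is an ancestor of $v$. It remains to decide whether some $Z\subseteq\Gamma_P$ joins $u$ and $v$.

Color the parts greedily in order, so that $Z$ differs from every $W\in N(Z)$ and from every member of $N(W)$ for such $W$. Use separate colors for $F$ and $T$. Boundedly many colors suffice, so we may restrict to one color class $\mathcal C$. Assume its parts lie in $T$. Otherwise exchange the roles of $u$ and $v$ in the numbers $a$ and $b$ below.

Number the vertices of $Z\in\mathcal C$ from the bottom up. Let $b_Z(v)$ be the first number on the root path of $v$, or $+\infty$ if there is none. Let $a_Z(u)$ be $\frac12$ plus the largest number of a vertex that has a contact, with carrier $Z$, to the root path of $u$. Let it be $-\infty$ if there is none. Then
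\[
Z\text{ joins $u$ and $v$}\iff a_Z(u)>b_Z(v).
\]

\paragraph{States}
Arrange $\mathcal C$ in a tree by inclusion of the sets $\Gamma_Z$, with an extra root that has a single state. Attach each vertex of $F$ and $T$ as a leaf to the lowest $Z$ with the vertex in $\Gamma_Z$, or to the root if there is none. The state of a leaf at $Z$ is the part of $N(Z)$ that its root path enters on leaving $\Gamma_Z$. This determines the state at the parent, so Lemma~\ref{lem:states} applies. Moreover:
\begin{quote}
(S)\quad If $Z'\in\mathcal C$ is a child of $Z\in\mathcal C$, then on leaves below $Z'$ the values $a_Z$ and $b_Z$ depend only on the state at $Z'$.
\end{quote}
Indeed, let the state be $W$. The coloring gives $Z\notin N(Z')$ and $Z\notin N(W)$. So while the root path is in $\Gamma_{Z'}\cup W$, it meets neither $Z$ nor a contact with carrier $Z$. The rest of the root path is determined by $W$.

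Let $Y$ be the highest member of $\mathcal C$ with $u\in\Gamma_Y\subseteq\Gamma_P$. If there is none, or if $v\notin\Gamma_Y$, the answer is no. Otherwise the candidates for joining $u$ and $v$ are the nodes from their lowest common ancestor $\nu$ up to $Y$.

\paragraph{The lowest candidate}
We decide whether $\nu$ joins $u$ and $v$. The state numbers $\sigma$ of $u$ at $\nu_u$ and $\sigma'$ of $v$ at $\nu_v$ are simple, so regard them as fixed. Consider any $Z\in\mathcal C$ and any child $m$ of it. Let $a(m)$ be the value of $a_Z$ on the $F$-leaves below $m$ with state number $\sigma$ at $m$. Let $b(m)$ be the value of $b_Z$ on the $T$-leaves below $m$ with state number $\sigma'$. These are well defined by (S). Use $-\infty$ and $+\infty$, respectively, if there are no such leaves. We must decide whether $a(\nu_u)>b(\nu_v)$.

We divide the children into boundedly many classes. Lemma~\ref{lem:keys} tells us the classes of $\nu_u$ and $\nu_v$. If they differ, we apply that lemma with key $a$ on the first class and key $b$ on the second. So we need only handle two children in the same class.

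The children with $a(m)=-\infty$ form one class, and the other children with $b(m)=+\infty$ form another. Inside these classes the answer is no. Every remaining child $m$ is a part. Choose leaves that realize $a(m)$ and $b(m)$. Let $\Lambda_m$ be the union of $\Gamma_m$, the root path of the first leaf up to the contact that defines $a(m)$, and the root path of the second leaf up to the last vertex before $Z$. This is a connected set disjoint from $Z$. It is attached to $Z$ by a contact at the vertex numbered $a(m)-\frac12$, and by a tree edge at the vertex numbered $b(m)$.

If $m$ and $m'$ are children of $Z$ with $a(m)\ne a(m')$ and $b(m)\ne b(m')$, then $\Lambda_m$ and $\Lambda_{m'}$ are disjoint. For a root path starting in $\Gamma_m$ avoids $\Gamma_{m'}$, and conversely. If the two $F$-paths shared a vertex, their values $a$ would both be the value of that vertex. The same holds for the $T$-paths and $b$.

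Extend the path $Z$ slightly at both ends and cut the sphere along it. We get a disc whose boundary runs up one side of $Z$ and down the other. Each $\Lambda_m$ gives a curve across this disc. Classify the children by the sides of $Z$ on which the two attaching edges arrive, and by whether $a(m)>b(m)$. Let $I_m$ be the closed interval with ends $a(m)$ and $b(m)$. Within a class, it suffices to decide whether one interval lies entirely before the other. There are two cases.

\emph{Both edges arrive on the same side.} We claim that $I_m$ lies entirely before $I_{m'}$ exactly when $a(m)<a(m')$ and $b(m)<b(m')$. Lemma~\ref{lem:keys} then finishes this case. Necessity is clear. If the inequalities hold and the intervals overlap, then their ends interleave. If the four attaching vertices are distinct, two disjoint curves cross, which is impossible. They can fail to be distinct only if $b(m)<b(m')=a(m)-\frac12$. But then the vertex numbered $b(m')$ is the end of a contact, and has one child in $Z$ and another outside $Z$. This too is impossible.

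\emph{The edges arrive on opposite sides.} Now $a(m)<a(m')$ and $b(m)>b(m')$ would make two disjoint curves cross. So no interval of the class lies in the interior of another. Form groups greedily: let $\xi_i$ be the smallest upper end of an ungrouped interval, and let group $i$ consist of the ungrouped intervals containing $\xi_i$. Intervals in one group intersect. An interval of group $i$ ends no later than $\xi_{i+1}$, since otherwise its interior would contain the interval that defines $\xi_{i+1}$. Intervals of groups $i+2,i+3,\dots$ start after $\xi_{i+1}$. Split the class by the parity of the group number. In each half, one interval lies before another exactly when its group number is smaller, and Lemma~\ref{lem:keys} applies.

\paragraph{The higher candidates}
Consider the triples $(Z,\alpha,\beta)$, where $Z\in\mathcal C$, $\alpha$ is the state at $Z$ of some $F$-leaf, and $\beta$ is that of some $T$-leaf. If the parent $Z^+$ of $Z$ is in $\mathcal C$, then by (S) the triple determines whether $Z^+$ joins two such leaves. If it does not join them, link the triple to the corresponding triple at $Z^+$. This gives a forest of triples.

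The \emph{span} of a component is the set of parts occurring in it. It is a connected subtree, and each part is in at most $12^2$ spans. So we can color the components with $12^2$ colors, in order of the depth of their top nodes, such that spans of one color are disjoint.

Let $C$ be the component of the triple formed by $\nu$ and the states of $u$ and $v$ there. A candidate strictly above $\nu$ joins $u$ and $v$ exactly when $Y$ is not in the span of $C$. The color $j$ of $C$ is simple by Lemma~\ref{lem:states}. Let $C_j$ be the component of color $j$ whose span contains $Y$; if there is none, we are done. Then $Y$ is in the span of $C$ exactly when $C=C_j$, that is, exactly when $\nu$ is in the span of $C_j$. This span meets the path from $u$ to $Y$ in a subpath from some node $w$ up to $Y$. So the condition says that $v$ is not below the child of $w$ towards $u$. That child depends only on $(u,P)$ and $j$, so this is an ancestor test.
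\end{proof}

\section{Acyclic planar single-source digraphs}\label{sec:single}

A \emph{rooted graph} is an acyclic plane digraph $H$ with a unique source $s$ and a chosen corner at $s$ in the outer face. Faces are open sets. The \emph{backward closure} $\bc(v)$ is the union of all dipaths ending in $v$. It contains every edge whose head it contains. Hence, for every face $\Phi$ of $\bc(v)$:
\begin{quote}
$(*)$\quad A dipath of $H$ that enters $\Phi$ stays in $\Phi$, and $\bc(w)\subseteq\bc(v)\cup\Phi$ for all $w\in\Phi$.
\end{quote}
A \emph{source corner} lies between two outgoing edges, and a \emph{target corner} between two incoming edges. The following is well known.

\begin{lemma}\label{lem:sides}
For $v\ne s$, each face of $\bc(v)$ has exactly one source corner and one target corner. So its boundary consists of two dipaths, which may overlap.
\end{lemma}
\begin{proof}
Let $\bc(v)$ have $n'$ vertices, $m'$ edges and $f'$ faces. Every vertex other than $s$ and $v$ has at least two corners between an incoming and an outgoing edge. By acyclicity, every face has a source corner and a target corner. This accounts for $2(n'-2)+2f'=2m'$ corners, which is all of them.
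\end{proof}

We call the two dipaths the \emph{sides} of the face, and their last vertex its \emph{top}.

\begin{definition}
A \emph{pocket} is a bounded face of some $\bc(v)$. Let $\tau(v)$ be the top of the outer face of $\bc(v)$, with $\tau(s)=s$. The vertex $v$ is \emph{exposed} if $\tau(v)=v$, that is, if $v$ is on the boundary of that face. The two sides of that face are then dipaths from $s$ to $v$: the path $\lambda(v)$ with the face on its left, and the path $\rho(v)$ with the face on its right. The graph $H$ is \emph{exposed} if all its vertices are.
\end{definition}

\begin{definition}
Let $z$ be exposed, and let $\Phi$ be a bounded face of $\bc(z)$ that contains an edge leaving $z$. The union of all dipaths starting with such an edge is a \emph{block} of $H$, with source $z$ and pocket $\Phi$.
\end{definition}

\begin{lemma}\label{lem:blocks}
Let $K$ range over the blocks, and let $z$ denote the source of $K$.
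\begin{enumerate}
\item[(a)] The sets $K-z$ partition the non-exposed vertices, and $\tau(v)=z$ for $v\in K-z$. Every edge with its tail in $K-z$ belongs to $K$. So only exposed vertices reach exposed vertices.
\item[(b)] An exposed vertex $y\ne z$ that reaches $K$ lies in the outer face of $K$, and $z\not\reach y$. So $K$ is a rooted graph, whose chosen corner is the one containing the edges into $z$.
\item[(c)] Every bounded face of $K$ is a face of $H$.
\item[(d)] The paths $\lambda(v)$ form a tree $T_l(H)$ on the exposed vertices. Likewise the paths $\rho(v)$ form a tree $T_r(H)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $z=\tau(v)$. The boundary of the outer face of $\bc(v)$ lies in $\bc(z)\subseteq\bc(v)$. So the two closures have the same outer face, and $z$ is exposed. If $v\ne z$, then $v$ lies in a bounded face of $\bc(z)$. By $(*)$ a dipath from $z$ to $v$ runs in that face, so $v$ is in a block with source $z$. Conversely, if $v\in K-z$ and $K$ has pocket $\Phi$, then $\bc(z)\subseteq\bc(v)\subseteq\bc(z)\cup\Phi$. So $\tau(v)=z\ne v$. Thus $v$ determines $z$ and $\Phi$, and hence $K$.

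(b) Since $y$ is exposed, a dipath from $z$ to $y$ would start in the outer face of $\bc(z)$. By $(*)$, $y$ would then reach nothing in $K$. So $z\notin\bc(y)$. Hence $\bc(y)$ is connected, contains $s$, and avoids $K$.

(c) By (b), a bounded face of $K$ avoids $\bc(z)$, so it lies in the pocket of $K$. If it contained a vertex or an edge of $H$, some dipath from $s$ would enter it by an edge with its tail in $K$. That edge would belong to $K$.

(d) Let $w$ be on $\lambda(v)$. The outer face of $\bc(w)$ contains that of $\bc(v)$. So it lies to the left of every edge of $\lambda(v)$ before $w$, and this initial part of $\lambda(v)$ is $\lambda(w)$.
\end{proof}

\subsection{Exposed graphs}

In this subsection $H$ is exposed.

\begin{lemma}\label{lem:laminar}
Any two pockets are nested or disjoint.
\end{lemma}
\begin{proof}
A pocket is also a face of the backward closure of its top. Suppose pockets $\Phi$ and $\Psi$, with tops $t$ and $t'$, intersect without being nested. Then $\Psi$ meets a side of $\Phi$, so $t\in\Psi$ by $(*)$. Similarly $t'\in\Phi$. Let $O$ be the outer face of $\bc(t')$. Since $\bc(t)\subseteq\bc(t')\cup\Psi$, the set $O$ avoids $\bc(t)$. Since $t'$ is exposed and lies in $\Phi$, the set $O$ meets $\Phi$. Hence $O\subseteq\Phi$, although $O$ is unbounded.
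\end{proof}

By $(*)$ and the definition of pockets, we have for all vertices $a$ and $v$:
\begin{equation}\label{eq:char}
a\reach v\iff a\text{ is not in the outer face of }\bc(v),\text{ and every pocket containing $a$ contains $v$.}
\end{equation}
The next lemma also follows from~\cite{BMT}.

\begin{lemma}\label{lem:exposed-simple}
Reachability in $H$ is simple.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:laminar}, the second condition in \eqref{eq:char} is an ancestor test in the forest of pockets. For the first, we claim that $a$ is in the outer face of $\bc(v)$ exactly when $a$ precedes $v$ in the left-to-right postorder of $T_l(H)$ or in the right-to-left postorder of $T_r(H)$.

If $a$ precedes $v$ in the first order, then $\lambda(a)$ branches off $\lambda(v)$ to the left, or extends it. In both cases it enters the outer face of $\bc(v)$; for an extension this holds because $H$ has no blocks. By $(*)$ it stays there. The second order is symmetric.

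Conversely, let $a$ be in the outer face. A dipath from $s$ to $a$ enters this face by an edge that leaves $v$, or leaves $\lambda(v)$ to the left, or leaves $\rho(v)$ to the right. By symmetry, some dipath $Q$ from $s$ to $a$ follows $\lambda(v)$ and then branches left or extends it. No edge of $\bc(a)$ leaves $\lambda(a)$ to the left. So if $\lambda(a)$ diverges from $Q$, it first does so to the left. Hence $a$ precedes $v$ in the first order.
\end{proof}

\begin{lemma}\label{lem:tips}
Suppose all out-neighbors of $s$ have in-degree $1$. Let $X$ be the set of these vertices, ordered around $s$ from the chosen corner. There is an interval system $A$ on $X$ such that every $w\ne s$ has $\pi,l,r\in X$ with
\[
\{x\in X\mid x\reach w\}=\{x\in[l,r]\mid \pi\in A_x\}.
\]
\end{lemma}
\begin{proof}
Let $\Psi_x$ be the smallest pocket containing $x$, or the whole plane if there is none. Put $A_x=X\cap\Psi_x$. A pocket contains $x\in X$ exactly when it contains the edge $sx$. It has at most one corner at $s$, and that corner does not contain the chosen one. So $A_x$ is an interval. By Lemma~\ref{lem:laminar}, $A$ is an interval system.

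Let $l$ and $r$ be the first and last elements of $X$ that reach $w$. The outer face of $\bc(w)$ has only one corner at $s$, so it contains exactly the elements of $X$ outside $[l,r]$. By \eqref{eq:char}, $x\reach w$ exactly when $x\in[l,r]$ and $w\in\Psi_x$. Choose $\pi$ so that $\Psi_\pi$ is smallest among the sets $\Psi_x$ containing $w$. Then $w\in\Psi_x$ is equivalent to $\Psi_\pi\subseteq\Psi_x$, and so to $\pi\in A_x$.
\end{proof}

\subsection{Reducing to exposed graphs}

\begin{definition}
An \emph{In-Out graph} $(G,H)$ is an acyclic plane digraph $G$ with a rooted subgraph $H$ such that every edge with its tail in $H$ belongs to $H$. As in~\cite{HRT}, the vertices of $H$ are \emph{green} and the others are \emph{red}. Backward closures, pockets and blocks are always taken in $H$.
\end{definition}

\begin{lemma}\label{lem:expose}
Let $(G,H)$ be an In-Out graph in which no red vertex lies in a bounded face of a block. There are In-Out graphs $(G_i,H_i)$ with $H_i$ exposed, and maps $\varphi_i\colon V(H)\to V(H_i)$, for $i=1,2,3$, such that:
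\begin{enumerate}
\item[(a)] Every red or exposed vertex $u$ is a vertex of each $G_i$, with the same color. For green $v$, we have $u\reach v$ in $G$ exactly when $u\reach\varphi_i(v)$ in $G_i$ for some $i$.
\item[(b)] If $K'$ is a block of a block of $H$, with source $z'$, then each $\varphi_i$ is constant on $K'-z'$.
\item[(c)] If all out-neighbors of $s$ have in-degree $1$ in $H$, then each $H_i$ has the same edges at $s$, in the same order, and their heads still have in-degree $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $G_1$, delete all non-exposed green vertices, and put $\varphi_1=\tau$. For $G_2$, do the following to every block $K$, with source $z$ and pocket $\Phi$.
\begin{enumerate}
\item Delete all vertices and edges of $K$ that are not in the tree $T_r(K)$.
\item Let $yz$ be the last edge of the side of $\Phi$ that has $\Phi$ on its right. Subdivide it by a vertex $z_K$. Move to $z_K$ all edge ends that lie in the corner of $\Phi$ at $z$. These belong to tree edges and to edges from red vertices. The tree is now rooted at $z_K$.
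\item Replace each non-root vertex $x$ of the tree by a dipath that starts at the end of its parent edge and runs counterclockwise around the position of $x$. Attach the other edges of $x$ to the right of this dipath, one per vertex, in the order they are met. End the dipath with one more vertex $x^*$.
\end{enumerate}
After step 3, an edge that entered $x$ reaches $x^*$ and all child edges to its left. For exposed $v$, put $\varphi_2(v)=v$. For $v\in K-z$, put $\varphi_2(v)=w^*$, where $w=\tau_K(v)$ and $\tau_K$ denotes $\tau$ in the rooted graph $K$. The mirror image of this construction, using $T_l(K)$, gives $G_3$ and $\varphi_3$.

Property (b) follows from Lemma~\ref{lem:blocks}(a), applied to $H$ and to $K$. For (c), note that $z$ is on both a bounded face and the outer face of $\bc(z)$, so it has in-degree at least $2$. The out-neighbors of $s$ are exposed and have in-degree $1$, so their edges from $s$ are untouched.

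\emph{The green graphs are exposed.} This is clear for $H_1$. In $H_2$, the backward closure of an exposed vertex of $H$ has only been subdivided. So these vertices are still exposed, and so is each $z_K$, which reaches $z$.

Let $x$ be any other vertex of $H_2$, in the tree made from $K$. Its backward closure $D$ consists of the path $Q$ from $y$ through $z_K$ and down the tree to $x$, some edges entering $Q$ from the right, and the backward closures of $y$ and of the tails of those edges. These tails are exposed in $H$ and differ from $z$. By Lemma~\ref{lem:blocks}(b), $z\notin D$. By $(*)$, $D$ lies in $\bc(z)\cup\Phi$, so it avoids the outer face of $\bc(z)$. As $z$ is on the boundary of that face, $z$ lies in the outer face of $D$. The edge $z_Kz$ leaves $Q$ to the left, and no edge of $D$ meets the interior of $Q$ on the left. So the outer face of $D$ follows the left of $Q$ all the way to $x$, and $x$ is exposed. The case of $H_3$ is symmetric.

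\emph{Property (a).} Map each new vertex to the vertex it came from, with $z_K\mapsto z$. This takes a dipath from $u$ to $\varphi_i(v)$ in $G_i$ to a dipath in $G$ from $u$ to a vertex that reaches $v$.

Conversely, take a dipath from $u$ to $v$ in $G$. If $v$ is exposed, the dipath lies in $G_1$. Otherwise $v\in K-z$ for a block $K$. Let $x$ be the first vertex of $K$ on the dipath. By Lemma~\ref{lem:blocks}(a), all earlier vertices are red or exposed. If $x=z$, then $u\reach\varphi_1(v)$ in $G_1$.

Suppose $x\ne z$. The vertex $u$ lies in the outer face of $K$, by hypothesis if it is red and by Lemma~\ref{lem:blocks}(b) if it is green. So the edge into $x$ lies in the outer face of the backward closure of $v$ in $K$, and $x$ belongs to that closure. Let $w=\tau_K(v)$. The edge therefore enters $w$, or enters the path $\rho(w)$ of $K$ from the right, or enters $\lambda(w)$ from the left. In the first two cases it reaches $w^*$ in $G_2$. The dipath up to this edge survives in $G_2$, with subdivision vertices inserted. So $u\reach\varphi_2(v)$ in $G_2$. The third case is symmetric.
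\end{proof}

\section{Acyclic planar In-Out graphs}\label{sec:inout}

\begin{theorem}\label{thm:inout}
In an In-Out graph $(G,H)$, reachability from $V(G)$ to $V(H)$ is simple.
\end{theorem}

We first treat the case where $H$ is a tree, then the case where $H$ is exposed, and then the general case.

\subsection{When the green graph is a tree}\label{sec:greentree}

\begin{lemma}\label{lem:tree}
If $H$ is a tree, reachability from red to green vertices is simple.
\end{lemma}
\begin{proof}
Delete the red vertices that reach no green vertex. Subdivide each edge from red to green by a red vertex. For each green $v$, add a red vertex $x_v$ whose only edge goes to $v$. Let $X$ be the set of all these new vertices. Each $x\in X$ has a single outgoing edge, with a green head $h(x)$.

Order $X$ by a walk around the tree, starting at a corner of its root. Let $B_x$ be the set of $y\in X$ with $h(y)$ in the subtree of $h(x)$. Then $B$ is an interval system. For red $u$ and green $v$,
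\[
u\reach v\iff\text{there is an $x\in X$ with $u\reach x$ and $x_v\in B_x$.}
\]

Contract the tree to one vertex and reverse all edges. Make the face at the starting corner the outer face. The result is a rooted graph $H'$. The out-neighbors of its source are the elements of $X$, in the same order. They have in-degree $1$, so they are exposed.

Apply Lemma~\ref{lem:expose} to $(H',H')$. We get that $u\reach x$ in $G$ exactly when $x\reach\varphi_i(u)$ in $H'_i$ for some $i$. By Lemma~\ref{lem:expose}(c) and Lemma~\ref{lem:tips}, for each $i$ these $x$ form a set $\{x\in[l,r]\mid\pi\in A_x\}$. Here $A$ depends only on $i$, and $(\pi,l,r)$ depends only on $i$ and $u$. Three applications of Theorem~\ref{thm:line} finish the proof.
\end{proof}

\subsection{General green graphs}\label{sec:greenany}

\begin{lemma}\label{lem:exposed-inout}
If $H$ is exposed, reachability from $V(G)$ to $V(H)$ is simple.
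\end{lemma}
\begin{proof}
Green $u$ are covered by Lemma~\ref{lem:exposed-simple}, so let $u$ be red. Let $\Psi$ be the smallest pocket containing $u$, if there is one. On each side of $\Psi$, take the first vertex that $u$ reaches, if any. We claim that $u\reach v$ exactly when one of the following holds:
\begin{itemize}
\item one of these at most two green vertices reaches $v$;
\item $u\reach v$ after all edges of $H$ outside $T_l(H)$ are deleted;
\item $u\reach v$ after all edges of $H$ outside $T_r(H)$ are deleted.
\end{itemize}
The first test is simple by Lemma~\ref{lem:exposed-simple}, and the other two by Lemma~\ref{lem:tree}. Each clearly implies $u\reach v$.

Now take a dipath from $u$ to $v$. If $\Psi$ exists and $v\notin\Psi$, the dipath meets a side of $\Psi$, and the first test succeeds. Otherwise every pocket containing $u$ contains $v$, by Lemma~\ref{lem:laminar}. No face of $\bc(v)$ contains $v$, so $u$ is in the outer face of $\bc(v)$. The first green vertex of the dipath is then on the boundary of that face, that is, on $\lambda(v)$ or $\rho(v)$. So the second or third test succeeds.
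\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inout}]
Build a hierarchy of rooted graphs. It has $H$ at depth $0$, and the children of a member are its blocks. For a member $K$ with source $z$, put $V_K=V(K)\setminus\{z\}$. By Lemma~\ref{lem:blocks}, these sets form a laminar family, no edge leaves $V_K$, and the bounded faces of $K$ are faces of $H$.

The source $s$ reaches all of $H$. Give every other vertex a \emph{home}. The home of a green $u$ is the deepest $K$ with $u\in V_K$, so $u$ is exposed in its home. For each face of $H$, choose a deepest member that has it as a bounded face, or $H$ if there is none. This is the home of all red vertices in that face.

Let $G_K$ consist of $K$, the red vertices with home $K$, and their outgoing edges. All heads of these edges are in $G_K$. So $(G_K,K)$ is an In-Out graph, and it satisfies the hypothesis of Lemma~\ref{lem:expose}. If $u$ has home $K$, a dipath from $u$ stays in $G_K$ unless it passes through $z$. Hence, for green $v$,
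\begin{equation}\label{eq:home}
u\reach v\iff (u\reach z\text{ and }z\reach v)\ \text{ or }\ (v\in V_K\text{ and }u\reach v\text{ in }G_K).
\end{equation}

Consider the second term. By Lemmas~\ref{lem:expose} and~\ref{lem:exposed-inout}, for fixed $K$ it is a simple relation between $u$ and $\varphi_K(v)=(\varphi_1(v),\varphi_2(v),\varphi_3(v))$. By Lemma~\ref{lem:expose}(b), $\varphi_K$ is constant on $V_{K'}$ whenever $K'$ is at least two levels below $K$. So Lemma~\ref{lem:subst} combines all homes of even depth, and separately all homes of odd depth. Thus the second term is simple.

For green $u$ the first term is false, by acyclicity. So reachability between green vertices is simple. For red $u$, the first term is a property of $u$ together with a query between the green vertices $z$ and $v$, where $z$ depends only on $u$. So it is simple too.
\end{proof}

\section{General planar digraphs}\label{sec:general}

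We recall the layering of Thorup~\cite{Thorup}. Let $G$ be acyclic and weakly connected, and let $L_0$ be the set of vertices reachable from some fixed vertex. Write $L_{<i}$ for the union of the layers before $L_i$. For odd $i$, let $L_i$ consist of the new vertices that reach $L_{<i}$. For even $i>0$, let it consist of the new vertices reachable from $L_{<i}$. The layers partition the vertices. No edge enters $L_{<i}$ when $i$ is even, and none leaves it when $i$ is odd. Hence every dipath either stays in one layer, or starts in an odd layer and moves once, into an adjacent even layer.

Let $G^i$ be induced by the layers up to $L_{i+1}$, with the connected set $L_{<i}$ contracted to one vertex if $i>0$. Reverse all edges if $i$ is odd. If $G$ is planar, then $G^i$ can be drawn as an In-Out graph. Its red vertices are $L_{i+1}$, and for $i>0$ its source is the contracted vertex. Up to the reversal, it has the same reachability on $L_i\cup L_{i+1}$ as $G$.

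\begin{theorem}\label{thm:main}
There are a constant $c$ and a Boolean function $f$ of $c$ variables with the following property. For any planar digraph with $n$ vertices, one can compute in polynomial time maps $p_j,q_j\colon V\to\{1,\dots,2n\}$, for $j=1,\dots,c$, such that for all vertices $u$ and $v$,
\[
u\reach v\iff f\bigl([p_1(u)\le q_1(v)],\dots,[p_c(u)\le q_c(v)]\bigr)=1.
\]
In particular, planar digraphs have reachability labels of $O(\log n)$ bits with constant query time.
\end{theorem}
\begin{proof}
Contract the strongly connected components; each vertex will inherit the numbers of its component. By Lemma~\ref{lem:subst} we may assume that the graph is weakly connected. Theorem~\ref{thm:inout}, applied to $G^i$, handles the pairs in $(L_i\cup L_{i+1})\times L_i$ for even $i$. It handles the pairs in $L_i\times(L_i\cup L_{i+1})$ for odd $i$. This covers all pairs joined by a dipath. For each parity of $i$ the instances are disjoint, so Lemma~\ref{lem:subst} shows that reachability is simple.

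To make $f$ independent of the graph, encode the truth table by constantly many further comparisons with fixed outcomes. Finally, replace the values of each pair $p_j,q_j$ by their ranks among the at most $2n$ values that occur.

Every step of the proofs is an explicit polynomial-time construction that produces polynomially many instances of polynomial size. The reductions are nested to constant depth, so the total time is polynomial.
\end{proof}

The extension to surfaces follows the usual route, as in~\cite{KKS}. We use a standard consequence of the tree-cotree decomposition~\cite{Eppstein}: in a connected graph of orientable genus $g$, every rooted spanning tree has at most $4g$ root paths whose deletion leaves a planar graph.

\begin{corollary}\label{cor:genus}
Digraphs of orientable genus $g$ have reachability labels of $O((g+1)\log n)$ bits with query time $O(g+1)$.
\end{corollary}
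\begin{proof}
Contract strong components and form the graphs $G^i$, which have genus at most $g$. Each vertex stores the names of the at most two graphs that contain it, and a label for each.

In $G^i$, extend an out-tree of the green graph to a spanning tree in which the parent edge of each red vertex is an outgoing edge. Every root path is then a union of two dipaths. So deleting at most $8g$ dipaths leaves a planar graph. For each of them, store the first position that $u$ reaches and the last position that reaches $v$. One comparison then decides whether $u$ reaches $v$ through that dipath. Dipaths that avoid them all are handled by Theorem~\ref{thm:main}.
\end{proof}

A poset has \emph{Boolean dimension} at most $d$ if there are $d$ linear orders on its elements such that, for all $x$ and $y$, the $d$ outcomes of comparing $x$ with $y$ determine whether $x\le y$. This is stricter than having bounded cost, since an element has only one position in each order. To bridge the gap we use Theorem~1 of Blake, Micek and Trotter~\cite{BMT}: \emph{a poset with a planar cover graph and a unique minimal element has Boolean dimension at most $10$.} By duality, the same holds with a unique maximal element.

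\begin{theorem}\label{thm:bdim}
Posets with planar cover graphs have bounded Boolean dimension.
\end{theorem}
\begin{proof}
One order and its reverse detect $x=y$, so let $x\ne y$. Apply the proof of Lemma~\ref{lem:keys} to a star. It shows that boundedly many linear orders suffice to compare $\kappa(x)$ with $\kappa(y)$ for any real function $\kappa$, and to recover boundedly many bits attached to $x$ and $y$.

Direct the cover graph upwards and layer each component. We can now tell whether $x$ and $y$ are in the same layer of the same component, and we know the parities of their layers.

Suppose they are in the same layer $L_i$. Reachability there is that of the green part of $G^i$, up to reversal. This is a poset with a planar cover graph and a unique minimal element, so the cited theorem gives $10$ orders for the layer. Concatenate these orders over all layers, and attach the truth table of each layer to its elements.

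If they are in different layers, then $x\le y$ is possible only when $x$ is in an odd layer and $y$ in an even one. Take the maps of Theorem~\ref{thm:main}. Let $\kappa_j$ equal $p_j$ on odd layers and $q_j$ on even layers. Comparing $\kappa_j(x)$ with $\kappa_j(y)$ for $j=1,\dots,c$ decides whether $x\le y$.
\end{proof}

\end{document}
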